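\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\p{\partial}
\def\m{\mathfrak{m}}
\def\eps{\varepsilon}
\def\II{\mathrm{II}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[On the topology of black hole horizons]{On the topology of black hole horizons in dimensions greater than three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which closed $3$-manifolds, and which closed simply connected manifolds of dimension at least five, occur as the outermost minimal boundary of an asymptotically flat manifold with nonnegative scalar curvature. They are exactly those that admit positive scalar curvature and bound an orientable manifold. The examples can be taken scalar-flat and arbitrarily close to equality in the Riemannian Penrose inequality.
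\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{sec-intro}

The Riemannian Penrose inequality estimates the mass of an asymptotically flat manifold by the area of its horizon. In dimension three the horizon is a union of spheres. In higher dimensions this inequality, and the Penrose-like inequality of McCormick and Miao \cite{MM} for non-minimal boundaries, allow many other topologies, and it is a basic question which of them occur. In this paper we answer the question for horizons of dimension three and for simply connected horizons of dimension at least five. We begin with the definitions and the known restrictions.

\begin{definition}
A connected Riemannian manifold $(M^n,g)$ with compact boundary is asymptotically flat if, outside a compact set, it is diffeomorphic to the exterior of a ball in $\R^n$, with $\p^k(g_{ij}-\delta_{ij})=O(|x|^{-\tau-k})$ for $k\le 2$ and some $\tau>\frac{n-2}{2}$, and with integrable scalar curvature $R_g$. Its ADM mass is denoted by $\m$.
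\end{definition}

\begin{definition}\label{def-horizon}
Let $M$ be asymptotically flat with $R_g\ge0$. We call $\Sigma=\p M$ the \emph{horizon} of $M$ if $\Sigma$ is minimal and every compact minimal hypersurface of $M$ is contained in $\Sigma$. Here minimal hypersurfaces may be immersed or singular, that is, they are stationary integral varifolds.
\end{definition}

A horizon is in particular outermost and outer minimizing. We write \emph{psc} for ``positive scalar curvature'', and $\omega_{n-1}$ for the volume of the unit sphere $S^{n-1}$.

\begin{thm}[Known restrictions]\label{thm-known}
Let $\Sigma$ be the horizon of $M^n$, with induced metric $\gamma$ and volume $|\gamma|$. Then $\Sigma$ admits a psc metric, and
\begin{equation}\label{eq-Penrose}
\m\ \ge\ \m_0(\gamma):=\frac12\left(\frac{|\gamma|}{\omega_{n-1}}\right)^{\frac{n-2}{n-1}}.
\end{equation}
\end{thm}

The first assertion is due to Galloway and Schoen \cite{GS}, with the borderline case settled by Galloway \cite{Ga}. Inequality \eqref{eq-Penrose} was proved by Huisken and Ilmanen \cite{HI} and Bray \cite{Br} for $n=3$, by Bray and Lee \cite{BL} for $n\le7$, and by Bi and Zhu \cite{BZ} in general. It is not used in our proofs.

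Our main results are converses to Theorem \ref{thm-known}.

\begin{thm}\label{thm-three}
For a closed $3$-manifold $\Sigma$, possibly disconnected, the following are equivalent.
\begin{enumerate}[(i)]
\item $\Sigma$ is the horizon of some asymptotically flat $4$-manifold with $R_g\ge0$.
\item Each component of $\Sigma$ is a connected sum of spherical space forms and copies of $S^2\times S^1$.
\item For every $\eps>0$, $\Sigma$ is the horizon of a scalar-flat asymptotically flat $4$-manifold with $\m<(1+\eps)\m_0(\gamma)$.
\end{enumerate}
\end{thm}

Thus every lens space, and the Poincar\'e homology sphere, is the horizon of time-symmetric vacuum data with an ordinary Euclidean end. If $R_g\ge0$ is all that is required, the metric on the horizon can be prescribed too.

\begin{thm}\label{thm-metric}
Let $(\Sigma,\gamma)$ be a closed orientable Riemannian $3$-manifold, possibly disconnected, such that
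\begin{equation}\label{eq-stable}
-\Delta_\gamma+\tfrac12R_\gamma\quad\text{is a positive operator.}
\end{equation}
For every $m>\m_0(\gamma)$, $(\Sigma,\gamma)$ is the horizon of an asymptotically flat $4$-manifold with $R_g\ge0$ which, outside a compact set, is the Schwarzschild manifold of mass $m$.
\end{thm}

\begin{remark}
By the Gauss equation, every strictly stable horizon satisfies \eqref{eq-stable}. If $R_\gamma>0$, the hypersurfaces close and parallel to $\Sigma$ in our construction are homothetic to $(\Sigma,\gamma)$, are outer minimizing, and have small constant mean curvature $H$. So the inequality of \cite{MM},
\[
\m\ge\m_0(\gamma)\Big(1-\frac{n-2}{n-1}\,\frac{\max H^2}{\min R_\gamma}\Big),
\]
is asymptotically sharp as $H\to0$ for every connected orientable psc $3$-manifold $(\Sigma,\gamma)$.
\end{remark}

\begin{thm}\label{thm-high}
A closed simply connected manifold $\Sigma$ of dimension at least five is a horizon if and only if it admits a psc metric and bounds a compact orientable manifold. In that case, for every $\eps>0$, it is the horizon of a scalar-flat manifold with $\m<(1+\eps)\m_0(\gamma)$.
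\end{thm}

\begin{remark}
By \cite{GL,St}, such a $\Sigma$ admits a psc metric unless it is spin with nonzero $\alpha$-invariant. For example, all closed simply connected manifolds of dimension six or seven are horizons, including all exotic $7$-spheres.
\end{remark}

The theorem of \cite{GS,Ga} holds more generally for outermost marginally outer trapped hypersurfaces in initial data $(M,g,k)$ with the dominant energy condition. There the converse is easier, and needs no assumption on the fundamental group.

\begin{thm}\label{thm-spacetime}
Let $(\Sigma,\gamma)$ be a closed manifold of dimension at least three that satisfies \eqref{eq-stable} and bounds a compact orientable manifold. Then $(\Sigma,\gamma)$ is the boundary of asymptotically flat initial data $(M,g,k)$ satisfying the dominant energy condition, such that the outer expansion $\theta^+=H+\tr_\Sigma k$ of $\Sigma$ vanishes and no other hypersurface enclosing $\Sigma$ has $\theta^+\le0$.
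\end{thm}

We next recall earlier work. Schwartz \cite{Sch} constructed outermost minimal hypersurfaces that are products of spheres. Dahl and Larsson \cite{DL} obtained the unit normal bundles of submanifolds of $\R^n$ of codimension at least three; for $n=4$ these are unions of copies of $S^3$ and $S^2\times S^1$. Lens space horizons are known in supergravity \cite{KL} and in Kaluza--Klein theory \cite{KR}. Theorem \ref{thm-metric} is the analogue of the theorem of Mantoulidis and Schoen \cite{MS} on $S^2$, which Cabrera Pacheco and Miao \cite{CM} extended to certain metrics on higher dimensional spheres.

The closest work is that of Li and Mantoulidis \cite{LM}. They computed the Bartnik mass of $3$-dimensional horizons, and its outer minimizing variant in higher dimensions, by means of psc cobordisms that nearly preserve volume. We use the same principle to control the mass, and the value $\m_0(\gamma)$ is theirs. What is added here is existence: to our knowledge, it had not been decided which manifolds admit an extension without interior minimal hypersurfaces. Kazaras \cite{Ka} showed that psc $3$-manifolds are psc null-cobordant, but a general psc cobordism contains minimal hypersurfaces that hide its boundary.

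The idea of the proof is to join $\Sigma$ to a round sphere by psc cobordisms, each carrying a function with mean convex level sets. Such a function excludes minimal hypersurfaces; compare \cite{Gr}. Three kinds of cobordism are used. The collars of \cite{MS} change the metric but not the topology. Thin mean convex handles, in the spirit of Lawson and Michelsohn \cite{LaM}, undo Gromov--Lawson surgeries. These do not suffice for spherical space forms, which require surgery in codimension two. For that we collapse a Seifert fibration and insert a small Taub--NUT core \cite{GH}, or its quotient by $\Z_2$, on one fiber.

The paper is organized as follows. Section \ref{sec-collars} treats collars and gluing. Sections \ref{sec-handle} and \ref{sec-nut} construct the handles and the Taub--NUT cobordism. The theorems are proved in Section \ref{sec-proof}.

\section{Mean convex cobordisms and collars}\label{sec-collars}

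Throughout, $d=n-1\ge3$ and $H=\operatorname{div}\nu$. Two psc metrics are \emph{isotopic} if, up to a diffeomorphism, they are joined by a path of psc metrics. For $g=N^2dt^2+\gamma_t$ we use the formula
\begin{equation}\label{eq-R}
R_g=R_{\gamma_t}-2N^{-1}\Delta_{\gamma_t}N-2N^{-1}\p_tH-|\II|^2-H^2 .
\end{equation}

\begin{definition}
A smooth function $F$ is \emph{admissible} at a point if $\tr_P\nabla^2F>0$ for every hyperplane $P\subset\ker dF$ at that point.
\end{definition}

At a regular point this says that the level set has $H>0$ with respect to $\nabla F$. If $F$ is admissible on a compact set, then for large $\Lambda$ we have there
\begin{equation}\label{eq-convex}
\tr_P\nabla^2F+\Lambda\,\big|dF|_P\big|^2>0\quad\text{for all hyperplanes }P,
\end{equation}
so $\nabla^2e^{\Lambda F}$ has positive trace on all hyperplanes. That property is preserved by regularized maxima. Hence the maximum of two admissible functions can be smoothed, near a compact set where they agree, to an admissible function.

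\begin{definition}
A \emph{mean convex cobordism} from $\gamma_-$ to $\gamma_+$ is a compact manifold $(W,g)$ with $R_g\ge0$ and boundary $(\p_-W,\gamma_-)\sqcup(\p_+W,\gamma_+)$ such that
\begin{enumerate}[(i)]
\item $\p_-W$ is minimal;
\item $R_g>0$ and $H>0$ on $\p_+W$, for the outward normal;
\item there is a function $F\ge0$ that vanishes exactly on $\p_-W$ and is admissible elsewhere.
\end{enumerate}
An \emph{end} for $\gamma_-$ is defined in the same way, with $\p_+W$ replaced by an exact Schwarzschild end on which $F$ is a proper function of the radius with positive derivative.

Let $t$ be the distance to $\p_-W$. We call $W$ \emph{regular} if $\p_-W$ is totally geodesic and, near it, $R_g>0$, the level sets of $t$ have $H\ge ct$ with $c>0$, and $F$ is a function of $t$ with positive derivative.
\end{definition}

\begin{lem}\label{lem-horizon}
Let $M$ be asymptotically flat with $R_g\ge0$ and minimal boundary. If $M$ carries a function $F$ as in (iii), then $\p M$ is the horizon of $M$.
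\end{lem}

\begin{proof}
Suppose $S$ is a compact stationary varifold with $c=\max_SF>0$. Choose $\Lambda$ as in \eqref{eq-convex} for the set $S\cap\{F\ge c/2\}$. Choose $\phi$ vanishing on $(-\infty,c/2]$, with $\phi''\ge\Lambda\phi'>0$ on $(c/2,\infty)$. Then $\int\operatorname{div}_S\nabla(\phi\circ F)>0$, which contradicts stationarity.
\end{proof}

\begin{lem}\label{lem-glue}
Let $W_1$ be a mean convex cobordism from $\gamma_0$ to $\gamma_1$, and let $W_2$ be a regular mean convex cobordism, or a regular end, starting at $\gamma_1$. After a change of metric near the interface, $W_1\cup W_2$ is a mean convex cobordism, or an end. It is regular if $W_1$ is.
\end{lem}

\begin{proof}
Near the interface write $g=dt^2+\gamma_t$, with $t\le0$ in $W_1$. Let $H_->0$ be the mean curvature of $\p_+W_1$. Taking the smoothed maximum with a steep linear function of $t$, we may assume that the function on $W_1$ is also a function of $t$, with positive derivative, near $t=0$.

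Let $\phi_\sigma$ be an even mollifier supported in $[-\sigma,\sigma]$ and nonincreasing in $|t|$. Replace $\gamma_t$ by $\gamma^\sigma=\gamma*\phi_\sigma$ near $t=0$, and return to $\gamma_t$ with a fixed cutoff. On $|t|\ge\sigma$ the change tends to zero in $C^2$. By \eqref{eq-R},
\[
R=R_{\gamma_t}-\tr\gamma''+\tfrac34|\gamma'|^2-\tfrac14(\tr\gamma')^2 .
\]
On $|t|\le\sigma$, the jump of $\gamma'$ contributes $\phi_\sigma(t)(2H_-+o(1))$ to the new scalar curvature, and the other terms are bounded. So $R>0$ where $\phi_\sigma(t)\ge\sigma^{-1/2}$. At the remaining points, the mollifier centered at $t$ has mass at most $\sigma^{1/2}$ on the opposite side of $0$. The other terms therefore sum to $R_g+o(1)$, and again $R>0$.

On both sides of the interface $|\gamma_t'|\le CH_t$. The new level sets thus have $H\ge(1-C\sigma)\,H*\phi_\sigma>0$ where the metric is $\gamma^\sigma$, and $H>0$ in the cutoff region by $C^2$ convergence. Finally, add a constant to the function on $W_2$ and join the two functions by an increasing function of $t$.
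\end{proof}

The next lemma is the collar of \cite{MS,CM}, together with a deformation found in \cite{LM}.

\begin{lem}\label{lem-collar}
\begin{enumerate}[(i)]
\item A metric satisfying \eqref{eq-stable} is joined to a psc metric by a path of metrics satisfying \eqref{eq-stable}.
\item Suppose $\gamma_0$ and $\gamma_1$ are joined by such a path, and each component of $\Sigma$ has larger volume for $\gamma_1$ than for $\gamma_0$. Then there is a mean convex cobordism from $\gamma_0$ to $\gamma_1$. It can be taken regular if $\gamma_0$ is psc.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Condition \eqref{eq-stable} holds exactly when $R_\gamma-2\Delta\phi-2|\nabla\phi|^2>0$ for some function $\phi$. For the metric $e^{2s\phi/(d-1)}\gamma$ and the function $(1-s)\phi$, this expression is a positive multiple of
\[
R_\gamma-2\Delta\phi-\Big[\tfrac{d-2}{d-1}\big(s^2+2s(1-s)\big)+2(1-s)^2\Big]|\nabla\phi|^2 .
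\]
The bracket is at most $2$ for $s\in[0,1]$, and $s=1$ gives a psc metric.

(ii) Rescale each component along the path to keep its volume constant, and make the path constant near its endpoints. By Moser's argument we may assume that the resulting path $\bar\gamma_s$, $s\in[0,1]$, has constant volume form. Choose a smooth family $u_s>0$ with $(-\Delta+\frac12R_{\bar\gamma_s})u_s>0$, and take $u_s=1$ near an endpoint where the metric is psc. For any positive function $f(s)$, \eqref{eq-R} shows that
\begin{equation}\label{eq-collar}
g=A^2u_s^2ds^2+f(s)^2\bar\gamma_s
\end{equation}
has $R_g=2f^{-2}u_s^{-1}(-\Delta+\frac12R_{\bar\gamma_s})u_s+O(A^{-2})$, which is positive for large $A$. The slices have $H=d\,f'/(Au_sf)$. Take $F=s$ and $f=1+cs^2$, with $c>0$ chosen on each component so that the last slice is isometric to $\gamma_1$.
\end{proof}

We also need the Schwarzschild-type collar. If $R_\gamma=d(d-1)\kappa$ for a constant $\kappa>0$, then
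\begin{equation}\label{eq-schw}
g=\frac{dr^2}{\kappa-2m(r)r^{2-n}}+r^2\gamma\qquad\text{has}\qquad R_g=2d\,m'(r)\,r^{1-n}.
\end{equation}
Suppose $2m(1)=\kappa$, $0\le2m'(1)<(n-2)\kappa$, and $2m(r)<\kappa r^{n-2}$ for $r>1$. Then $g$ is smooth in arclength on $r\ge1$, the slice $r=1$ is totally geodesic, and the other slices have $H>0$, with $H\ge ct$ near $r=1$.

\begin{definition}
A psc metric $\gamma$ is \emph{good} if for every $\eps>0$ it has a regular end of mass less than $\m_0(\gamma)+\eps$.
\end{definition}

This property is invariant under scaling. The round sphere is good: use \eqref{eq-schw} with $m$ nondecreasing, eventually constant, and $m'(1)>0$. Lemmas \ref{lem-glue} and \ref{lem-collar} give the following criterion.

\begin{lem}\label{lem-good}
Let $\gamma$ be psc. Suppose that for every $\eps>0$ there are a metric $\gamma_\eps$ isotopic to $\gamma$, giving each component larger volume than $\gamma$ does, and a regular mean convex cobordism from $\gamma_\eps$ to a good metric of volume less than $(1+\eps)|\gamma|$. Then $\gamma$ is good. \qed
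\end{lem}

If $\Sigma$ is connected, scaling shows that it is enough to find such cobordisms with \emph{volume ratio} $|\gamma_+|/|\gamma_-|$ less than $1+\eps$. Likewise, a metric isotopic to a good metric, with the same volume on each component, is good.

The last lemma of this section is a simple case of local flexibility \cite{BH}.

\begin{lem}\label{lem-jet}
Let $g$ be psc, let $Z$ be a closed submanifold, and let $\rho$ be the distance to $Z$. Let $g_1$ be a psc metric near $Z$ with $g_1-g=O(\rho^2)$. Then $g$ can be deformed through psc metrics, in an arbitrarily small neighborhood of $Z$ and by an arbitrarily small amount in $C^1$, so that it equals $g_1$ near $Z$. Common isometries of $g$ and $g_1$ preserving $Z$ are retained.
\end{lem}

\begin{proof}
Take a cutoff $\chi(\rho)$, equal to $1$ near $0$ and supported in $\rho<\eps$, with $\rho|\chi'|+\rho^2|\chi''|\le\eps$. For $s\in[0,1]$, the metric $g+s\chi(g_1-g)$ has scalar curvature $(1-s\chi)R_g+s\chi R_{g_1}+O(\eps)$.
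\end{proof}

In particular, any psc metric can be made round of curvature $1$ near a given point.

\section{Thin mean convex handles}\label{sec-handle}

Let $(\Sigma,\gamma)$ contain a Riemannian product $Y\times B$. Here $Y=\p X$ for a compact manifold $X$ with product collar, and $B$ is a geodesic ball of radius $\rho_0\le\frac12$, dimension $b\ge2$ and constant curvature $0$ or $1$. Assume that $\Sigma$ and $X\times B$ have scalar curvature at least $c_0>0$. Let $\rho$ be the radial coordinate on $B$, and put
\[
\Sigma'=(\Sigma\setminus(Y\times B))\cup(X\times S^{b-1}).
\]

\begin{prop}\label{prop-handle}
Let $\eta>0$ be small in terms of $n,c_0,\rho_0$, and let $\delta>0$ be small in terms of these and $\eta$. There is a regular mean convex cobordism from $\gamma$ to a metric $\gamma'$ on $\Sigma'$ with
\[
|\gamma'|\le(1+C\eta)\big(|\gamma|+C\delta^{1/4}(|X|+|Y|)\big),\qquad C=C(n,\rho_0).
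\]
The metric $\gamma'$ is conformal to a metric $\gamma''$ with the following properties.
\begin{enumerate}[(i)]
\item $\gamma''$ is obtained from $\gamma$ by replacing $Y\times B$ with $(Y\times\mathcal A)\cup(X\times S^{b-1})$. Here $\mathcal A$ is a rotationally symmetric annulus ending in a cylinder over the round sphere $S^{b-1}$, and it depends only on $B$ and $\delta$.
\item If $R_{\gamma''}\ge c_0/2$, then $\gamma'$ is psc and isotopic to $\gamma''$.
\item If $b\ge3$, $B$ has curvature $1$, $Y$ is flat and $R_X\ge0$, then $\gamma'$ is psc.
\end{enumerate}
\end{prop}

\begin{proof}
Give $W_0=(\Sigma\times[0,3])\cup(X\times B)$, glued along $Y\times B\times\{3\}$, the product metric $g_0$. Let $t$ be the coordinate on $[0,3]$, extended by $3$ on $X\times B$. Fix $\psi(t)$ with $\psi=t^2$ near $0$, $\psi'>0$ on $(0,\frac52)$, and $\psi$ constant for $t\ge\frac52$. Put $w=\eta\psi$ and $g=e^{2w}g_0$. For small $\eta$ we have $R_g>0$, and $t$ is admissible on $0<t<\frac52$.

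We construct $\Sigma'$ as a hypersurface of $W_0$. Outside $Y\times B$ it is the slice $t=1$. Over $Y\times B$ it is generated by a curve in the $(\rho,t)$ plane. The curve starts at $(\rho_0,1)$ and moves inward and upward, at an angle $\vartheta$ to the horizontal given by
\[
\sin\vartheta=(\delta/\rho)^{1/4}\chi(\rho).
\]
Here $\chi$ is a fixed cutoff, equal to $1$ for $\rho\le\rho_0/2$ and to $0$ near $\rho_0$. The curve becomes vertical at $\rho=\delta$, after rising by $O(\delta^{1/4})$. For $\rho\le\rho_0/2$ its curvature is $\kappa=\sin\vartheta/(4\rho)$. Smooth its junction with the vertical line, keeping $0\le\kappa\le\sin\vartheta/(3\rho)$. The hypersurface then continues as the tube $\rho=\delta'$, with $\delta'$ close to $\delta$, through the rest of $W_0$. Let $W$ be the region between $\{t=0\}$ and $\Sigma'$, and let $\gamma'$, $\gamma''$ be the metrics induced on $\Sigma'$ by $g$, $g_0$. The volume estimate and (i) follow directly.

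On $\rho\le\rho_0/2$, the nonzero $g_0$-principal curvatures of $\Sigma'$ are $-\kappa$ and, with multiplicity $b-1$, a number $\mu\ge0.9\sin\vartheta/\rho>2\kappa$. So the $g_0$-mean curvature $H_0$ is positive there. Elsewhere $\Sigma'$ converges smoothly to $\{t=1\}$ as $\delta\to0$. Hence
\[
H=e^{-w}(H_0+d\,\eta\psi'\cos\vartheta)>0
\]
on all of $\Sigma'$ for small $\delta$.

The part $W'$ of $W$ where $t\ge\frac32$ lies in $\rho\le\delta'$. Fix $\zeta(t)$ with $\zeta=0$ near $\frac32$ and $\zeta=4$ for $t\ge2$, and put $F_1=(\rho/\delta')^2+\zeta(t)$ on $W'$. The $g_0$-Hessian of $\rho^2$ is nonnegative, and at least $1$ on a subspace of dimension $b\ge2$. So the trace of the $g$-Hessian of $F_1$ on any hyperplane is at least $c(\delta')^{-2}-C(\delta')^{-1}-C>0$. Moreover $F_1<t$ near $t=\frac32$, and $F_1>t$ for $t\ge2$. The smoothed maximum of $t$ and $F_1$ is therefore admissible off $\{t=0\}$, and $W$ is a regular mean convex cobordism.

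On $\Sigma'$ we have $|\nabla w|\le C\eta$ and
\[
\Delta_{\gamma''}w=\eta(\psi''|\nabla t|^2-\psi'H_0\cos\vartheta)\le C\eta .
\]
So for $s\in[0,1]$ the scalar curvature of $e^{2sw}\gamma''$ is at least $e^{-2sw}(R_{\gamma''}-C\eta)$. This proves (ii). In case (iii), the Gauss equation gives, on $\rho\le\rho_0/2$,
\[
R_{\gamma''}\ge(b-1)(b-2\sin^2\vartheta)+(b-1)\mu\big((b-2)\mu-2\kappa\big)\ge2,
\]
while $R_{\gamma''}\ge c_0/2$ elsewhere for small $\delta$. The same estimate applies.
\end{proof}

A \emph{torpedo} of radius $\epsilon$ is the rescaling of a fixed rotationally symmetric disc of nonnegative curvature that ends in a cylinder of radius $\epsilon$; it is psc in dimensions at least three. We use the following theorem of Gromov and Lawson \cite{GL} and Gajer \cite{Gaj}. If $S^k\times D^q$ is embedded in a psc manifold and $q\ge3$, then the metric is isotopic to one that is, near $S^k$, the product of the unit sphere and a torpedo. The construction is equivariant for a compact group fixing $S^k$ and acting orthogonally on $D^q$ \cite{Ha}. Connected sums of psc manifolds can be formed by changing the metrics in arbitrarily small balls, with an arbitrarily small loss in the lower bound for the scalar curvature.

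\begin{prop}\label{prop-surgery}
Let $\Sigma'$ be a connected $d$-manifold with a good metric. Let $\Sigma$ be obtained from it by surgery on a sphere $S^k$ with $1\le k\le d-3$. Then $\Sigma$ has a good metric. In the equivariant situation just described, if the given metric is invariant, the new one can be taken invariant.
\end{prop}

\begin{proof}
Put $q=d-k\ge3$. We may assume the good metric is the product of $S^k$ and a torpedo of radius $\epsilon_0$ near $S^k$. For $0<\epsilon\le\epsilon_0$, insert in the neck a long cylinder along which the radius of $S^{q-1}$ decreases slowly from $\epsilon_0$ to $\epsilon$, and end with the torpedo $X$ of radius $\epsilon$. This gives a continuous family of psc metrics $\gamma'_\epsilon$ on $\Sigma'$, all good, with a positive lower bound for the scalar curvature that is independent of $\epsilon$.

Fix a metric on $D^{k+1}$ that is a product near its boundary, the unit sphere, and contains a flat ball $B$. Let $Y=\p X$. Replacing $S^k\times X$ by $D^{k+1}\times Y$ gives metrics $\gamma_\epsilon$ on $\Sigma$. For small $\epsilon$ they are mutually isotopic, and their scalar curvatures and volumes have positive lower bounds independent of $\epsilon$.

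Apply Proposition \ref{prop-handle} with $b=k+1\ge2$, choosing first $\eta$, then $\delta$, and then $\epsilon$. The volume ratio can be made less than any number greater than $1$. The metric $\gamma''$ differs from $\gamma_\epsilon'$ only in that $S^k\times X$ is replaced by $(\mathcal A'\times Y)\cup(S^k_{\delta'}\times X)$, where the annulus $\mathcal A'=(D^{k+1}\setminus B)\cup\mathcal A$ does not depend on $\epsilon$.

Deform $\mathcal A'$ to a cylinder over the unit sphere, keeping it a product near both ends and changing $\delta'$ to $1$. This is a compact family independent of $\epsilon$, whereas the scalar curvatures of $X$ and $Y$ are at least $c\,\epsilon^{-2}$. So for small $\epsilon$, condition (ii) of Proposition \ref{prop-handle} holds, and $\gamma''$ is isotopic to $\gamma'_\epsilon$ with a longer neck. Thus $\gamma'$ is good, and Lemma \ref{lem-good} shows that $\gamma_\epsilon$ is good. Each step preserves the symmetry.
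\end{proof}

For a compact connected manifold $\Omega$ with nonempty boundary, let $\Sigma_\Omega=\p(\Omega\times D^2)$, with $O(2)$ acting through the second factor. The following lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem-invariant}
Any two $O(2)$-invariant psc metrics on $\Sigma_\Omega$ are isotopic.
\end{lem}

\begin{prop}\label{prop-ring}
If $Z$ is a closed simply connected psc manifold of dimension $d-1\ge6$, then $Z\times S^1$ has a good metric.
\end{prop}

\begin{proof}
Make $Z$ round on a ball $B$, and put $\Omega=Z\setminus B$. By Smale's theorem, $\Omega$ is built from a disc by attaching handles of index $j$ with $2\le j\le d-3$. Attaching a $j$-handle changes $\Sigma_\Omega$ by an equivariant surgery on a sphere $S^{j-1}$ in the fixed set, of codimension $d-j+1\ge3$. Starting from the round sphere, Proposition \ref{prop-surgery} gives an invariant good metric on $\Sigma_\Omega$. By Lemma \ref{lem-invariant}, all invariant psc metrics on $\Sigma_\Omega$ are good.

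Apply Proposition \ref{prop-handle}(iii) to the product $Z\times S^1$, with $Y=S^1$ and $X$ a $2$-dimensional torpedo. We obtain cobordisms to invariant psc metrics on $\Sigma_\Omega$, with volume ratio as small as Lemma \ref{lem-good} requires.
\end{proof}

\section{A Taub--NUT cobordism}\label{sec-nut}

Let $\Sigma_1$ be a closed orientable $3$-manifold with an effective circle action without fixed points. Suppose that its orbit space $\mathcal O$ has an orbifold metric $g_{\mathcal O}$ of positive curvature that is rotationally symmetric near a point $x_0$ of order $p\in\{1,2\}$. A neighborhood of the orbit over $x_0$ is $(B\times S^1)/\Z_p$, where $B$ is a disc. Let $\varphi$ and $\psi$ be the angles on $B$ and $S^1$. For $p=2$ the group is generated by $(\varphi,\psi)\mapsto(\varphi+\pi,\psi+\pi)$.

Let $\Sigma_1'$ be the Dehn surgery on this orbit whose new meridian is tangent to
\[
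\xi=\p_\varphi-\p_\psi .
\]
If $p=1$, the meridian $\mu$ is replaced by $\mu-\lambda$, where $\lambda$ is the class of an orbit. If $p=2$, the exceptional orbit is replaced by a principal one: in the angles $\varphi$ and $\psi'=\psi+\varphi$, the generator acts by $(\varphi,\psi')\mapsto(\varphi+\pi,\psi')$.

\begin{prop}\label{prop-nut}
Let $\Sigma_2$ be a closed connected psc $3$-manifold, and let $\eps>0$. There is a regular mean convex cobordism, with volume ratio less than $1+\eps$, from a psc metric on $\Sigma_1\#\Sigma_2$ to a psc metric on $\Sigma_1'\#\Sigma_2$.
\end{prop}

\begin{proof}
Choose a connection form $\theta_0$ on $\Sigma_1$ equal to $d\psi$ over $B$. For small $\ell>0$, the metric $g_{\mathcal O}+\ell^2\theta_0^2$ has scalar curvature $R_{\mathcal O}-O(\ell^2)$. Take the connected sum with a rescaled $\Sigma_2$, away from the orbits over $B$. This gives a metric $\gamma$ with $R_\gamma\ge c_0>0$, where $c_0$ is independent of $\ell$.

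Let $w=\eta t^2$ for $t\in[0,3]$. Away from $B$ the cobordism is the product with $[0,3]$, with metric $e^{2w}(dt^2+\gamma)$ and function $F=t$. Over $B$ we first work on the $p$-fold cover. The parameters are chosen in the order $\eta$, $r_0$, $\ell$.

\smallskip
\noindent\emph{Step 1: the metric.} On $Q=[0,3]\times B$ put $h=e^{2w}(dt^2+g_{\mathcal O})$ and $\phi=e^{\chi w}$. Here $\chi$ is a radial cutoff on $B$, equal to $0$ near the center and to $1$ near $\p B$. For small $\eta$, the metric $e^{2w}(dt^2+\gamma)$ is psc, and $R_h-2\Delta_h\phi/\phi>0$. Also
\begin{equation}\label{eq-slices}
H_h+\p_\nu\log\phi\ge ct\quad\text{on the level sets of }t .
\end{equation}
Let $o=(2,x_0)$. By Lemma \ref{lem-jet} we can make $h$ round of curvature $1$ near $o$, preserving these inequalities and the rotational symmetry. We may assume $0.95\le|\nabla t|\le1.05$. Let $(r,\vartheta,\varphi)$ be geodesic polar coordinates at $o$, with $\vartheta=0$ on the forward half-axis $\{t>2\}\times\{x_0\}$. Choose $r_0$ small, so that $h$ is round and $\phi=1$ on $r\le r_0$.

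Choose a smooth rotationally symmetric function $a$ on $Q\setminus\{o\}$ such that
\begin{itemize}
\item $a=\frac12(1+\cos\vartheta)$ for $r\le r_0$;
\item $a=1$ on the forward half-axis;
\item $a=0$ on the backward half-axis, for $t\le1$, and near $[0,3]\times\p B$.
\end{itemize}
The form
\[
\theta=d\psi+a\,d\varphi=d\psi'+(a-1)\,d\varphi
\]
is a smooth connection on a circle bundle over $Q\setminus\{o\}$, with fiber coordinate $\psi$ off the forward half-axis and $\psi'$ near it. Let $\chi_0(r)$ be a cutoff equal to $1$ for $r\le r_0/2$ and to $0$ for $r\ge r_0$, and put
\begin{equation}\label{eq-GH}
V=1+\tfrac\ell2\chi_0(r)\cot r,\qquad g=Vh+V^{-1}\ell^2\phi^2\theta^2 .
\end{equation}
This agrees with $e^{2w}(dt^2+\gamma)$ near $\p B$ and induces $\gamma$ at $t=0$.

Add one point over $o$, using the coordinates
\[
z_1=\sqrt{2r}\cos\tfrac\vartheta2\,e^{i\psi'},\qquad z_2=\sqrt{2r}\sin\tfrac\vartheta2\,e^{i\psi}.
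\]
Then $\theta$ is the Hopf connection, and $\frac{1}{2r}(dr^2+r^2g_{S^2})+2r\theta^2$ is the Euclidean metric of $\mathbb C^2$. The three corresponding coefficients of $g/\ell$ differ from these by factors that are smooth functions of $|z|^2=2r$ and equal $1$ at $z=0$. So $g$ is smooth at the added point.

Where $\phi=1$, the Kaluza--Klein formula and the conformal change formula give
\[
R_g=V^{-1}\Big(R_h-\frac{\Delta_hV}{V}+\frac{|dV|^2-\ell^2|d\theta|^2}{2V^2}\Big).
\]
For $r\le r_0/2$ the function $V$ is harmonic and $|dV|=\ell|d\theta|=\ell/(2\sin^2r)$. Thus $R_g=6/V\ge0$ there. Outside this ball, $V\to1$ in $C^2$ as $\ell\to0$, and $d\theta$ is bounded. So $R_g\to R_h-2\Delta_h\phi/\phi>0$.

In the same way the slice $t=3$ is psc for small $\eta$ and $\ell$. Its volume is at most $e^{27\eta}|\gamma|$.

\smallskip
\noindent\emph{Step 2: the function.} Put $F=t+v(r)$, where $v=0$ for $r\ge r_0$ and
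\[
v'(r)=\tfrac12\,(1+2r/\ell)^{-1/4}\chi_0(r).
\]
Then $0<|\nabla F|_h\le\frac85$ on $Q\setminus\{o\}$. The area element of a level set of $F$ in $g$ is a constant times $V^{1/2}\phi$ times its area element in $h$. So $F$ is admissible over $Q\setminus\{o\}$ wherever
\begin{equation}\label{eq-adm}
\tr_P\nabla_h^2F+\langle\nabla F,\nabla\log(V^{1/2}\phi)\rangle_h>0,\qquad P=\ker dF\subset TQ .
\end{equation}
Outside the ball $r\le r_0/2$ this follows, for $t>0$ and small $\ell$, from \eqref{eq-slices}. Indeed $v$ and $V-1$ tend to zero in $C^2$ there, and they vanish near $t=0$.

Inside the ball let $c=|\langle\nabla F,\p_r\rangle|/|\nabla F|$. We have $v''\ge-v'/(4r)$ and
\[
\frac{|V'|}{V}=\frac{\ell/2}{\sin r\,(\sin r+\frac\ell2\cos r)}\le\big(2+O(r^2)\big)\frac{v'}{r},
\]
uniformly in $\ell$. Therefore
\begin{gather*}
\tr_P\nabla^2v=v''(1-c^2)+v'\cot r\,(1+c^2)\ge\frac{v'}r\Big(\frac34+\frac54c^2-O(r^2)\Big),\\
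\tfrac12|\langle\nabla F,\nabla\log V\rangle|\le\frac{v'}r\Big(\frac85c+O(r^2)\Big).
\end{gather*}
The plane $P$ makes an angle $O(v')$ with $\ker dt$, so $\tr_P\nabla^2t\ge c_1-Cv'$. The constants $c_1>0$ and $C$ are independent of $r_0$ and $\ell$. Since $\frac34+\frac54c^2-\frac85c>\frac15$, the left side of \eqref{eq-adm} is at least
\[
c_1+v'\Big(\frac1{5r}-O(r)-C\Big),
\]
which is positive if $r_0$ was chosen small.

At the added point, with $\kappa=|\nabla t|(o)$,
\begin{equation}\label{eq-Hess}
F=F(o)+\tfrac12\big(\tfrac12+\kappa\big)|z_1|^2+\tfrac12\big(\tfrac12-\kappa\big)|z_2|^2+O(|z|^4).
\end{equation}
The sum of the three smallest eigenvalues of the Hessian is a positive multiple of $\frac32-\kappa>0$. So $F$ is admissible there too. Finally, $F>0$ for $t>0$, and $F=t$ near both boundary components. This proves the proposition for $p=1$.

\smallskip
\noindent\emph{Step 3: the case $p=2$.} The field $\xi$ is Killing, preserves $F$, and generates the group $\Z_2$ at time $\pi$. Near the added point this group acts by $(z_1,z_2)\mapsto(z_1,-z_2)$. Its fixed set is the disc $D$ lying over the closed forward half-axis, which is also the zero set of $\xi$. The quotient has cone angle $\pi$ along $D$, and we round off this cone; compare \cite{LM2}.

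Fix $\ell$. We first make $R_g>0$ at the added point, the only place where it vanishes. To do this, multiply $g$ by $e^{2\sigma f}$, where $\sigma>0$ is small and $f$ is an invariant function, supported near that point and equal to $-|z|^2$ close to it. All the other properties are open and so persist.

Near $D$ write $g=\bar g+L^2\alpha^2$, where $L=|\xi|$, $\alpha=\xi^\flat/L^2$ and $\bar g$ is the horizontal part. Since $\xi$ rotates the normal planes of $D$ with unit speed,
\[
|\nabla L|^2=1+O(L^2),\qquad\Delta\log L=O(1),\qquad|d\alpha|=O(1).
\]
Let $\beta$ be a function of $s=\log L$ that equals $\log2$ near $D$ and vanishes for $L\ge L_0$, and put
\[
\hat g=\bar g+e^{2\beta}L^2\alpha^2 .
\]
This descends to a smooth metric on the quotient, in which $2\varphi$ is the angle around $D$. Put $y=-d\beta/ds$. The Kaluza--Klein formula for $\xi$ gives
\begin{align*}
R_{\hat g}&=R_g-2\big(\Delta\beta+|\nabla\beta|^2+\langle\nabla\log L,\nabla\beta\rangle\big)-\tfrac12(e^{2\beta}-1)L^2|d\alpha|^2\\
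&=R_g+2L^{-2}(\dot y+y-y^2)+O(|y|+|\dot y|+L_0^2).
\end{align*}
Given small $L_0$ and $\epsilon$, we can choose $y\ge0$ with compact support in $s<\log L_0$ and
\[
\int y\,ds=\log2,\qquad y+|\dot y|\le\epsilon,\qquad\dot y+y-y^2\ge-\epsilon L^2 .
\]
Indeed, as $s$ increases, let $y$ rise slowly from $0$ to a small constant, remain constant for the time needed to fix the integral, and then decay at a rate at most that of $e^{-s/2}$. If this happens far enough to the left, $y$ is as small as we like near $L_0$ and can be cut off there. Thus $R_{\hat g}>0$. The same formula, applied within the slice $t=3$, shows that this slice remains psc. Its volume changes by an arbitrarily small amount.

Since $F$ is invariant under $\xi$, we have $\langle\nabla F,\nabla L\rangle=O(L)$. The change of metric leaves $|\nabla F|$ unchanged, and adds $\langle\nabla F,\nabla\beta\rangle=O(\epsilon)$ to $\tr_{\ker dF}\nabla^2F$ at regular points. This trace has a positive lower bound near $D$, by compactness. At the added point the eigenvalues of the Hessian, read off from \eqref{eq-Hess}, are unchanged. So $F$ remains admissible, and the quotient is the required cobordism.
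\end{proof}

\section{Proof of the theorems}\label{sec-proof}

We first pass from $R_g\ge0$ to $R_g=0$. The scalar curvature is traded for high-frequency waves, an idea familiar from \cite{Bu}. The waves are chosen so that they do not change the mean curvature of the level sets of $F$.

\begin{prop}\label{prop-vacuum}
If $\Sigma$ has a good metric, then for every $\eps>0$ it is the horizon of a scalar-flat manifold with $\m<(1+\eps)\m_0(\gamma)$, where $\gamma$ is the induced metric.
\end{prop}

\begin{proof}
By the solution of the Yamabe problem, the good metric is conformal, and hence isotopic, to one with the same volume and constant positive scalar curvature on each component. This metric is good as well. Begin with a short collar \eqref{eq-schw} in which $m$ is constant near $r=1$ and $m'>0$ at the other boundary. Attach an end by Lemma \ref{lem-glue}. We obtain $(M,g,F)$ with mass as close to $\m_0$ as we wish, such that $R_g\ge0$ has compact support away from $\Sigma$. Near $\Sigma$, $F$ is the distance $t$, and $H\ge ct$.

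The critical set of $F$ has measure zero, since the Hessian does not vanish on it. Choose finitely many disjoint boxes in $\{R_g>0,\ dF\ne0\}$ on which $g=N^2d\tau^2+\gamma_\tau$ with $\tau=F$. Choose a smooth function $a$, compactly supported in their union, such that
\[
R_0:=R_g-\frac{a^2}{2N^2}\ge0
\]
is as small as we wish in $L^{2n}$. On each box pick two orthonormal fields tangent to the level sets. Let $T_s$ act on their span by $\left(\begin{smallmatrix}\cos s&\sin s\\ \sin s&-\cos s\end{smallmatrix}\right)$, and by zero on its orthogonal complement. Define $g_j$ by replacing $\gamma_\tau$ with $\gamma_\tau(\exp(j^{-1}aT_{j\tau})\,\cdot,\cdot)$.

As $T_s$ is trace-free, the volume forms of the level sets are unchanged, and so is $H$. Thus $\tr_{\ker dF}\nabla^2F$ is unchanged. The change in $\gamma_\tau$ and in its tangential derivatives is $O(1/j)$. By \eqref{eq-R},
\[
R_{g_j}=R_0-aN^{-1}\langle\II,T'_{j\tau}\rangle+O(1/j),\qquad T_s'=dT_s/ds .
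\]
So $R_{g_j}$ is bounded and converges weakly to $R_0$, while $g_j\to g$ uniformly with bounded first derivatives.

Since $R_0\ge0$, Rellich's theorem shows that the conformal Laplacian of $g_j$ is coercive for large $j$. Hence there is a solution of
\[
\tfrac{4(n-1)}{n-2}\Delta_{g_j}u_j=R_{g_j}u_j,\qquad\p_\nu u_j=0\ \text{on }\Sigma,\qquad u_j\to1\ \text{at infinity}.
\]
By $W^{2,2n}$ estimates, $u_j$ converges in $C^1$ to the solution of the same problem for $g$ with potential $R_0$. That solution is as close to $1$ in $C^1$ as we wish. Near $\Sigma$ and near infinity, $u_j$ is harmonic for the fixed metric $g$. Therefore $|\p_tu_j|\le\epsilon t$ near $\Sigma$ and $|\nabla u_j|\le\epsilon|x|^{1-n}$ near infinity, with $\epsilon$ as small as we wish.

It follows that $F$ is still admissible off $\Sigma$ for the scalar-flat metric $u_j^{4/(n-2)}g_j$. The boundary is still minimal, and the mass and the boundary volume change by arbitrarily small amounts. Now apply Lemma \ref{lem-horizon}.
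\end{proof}

\begin{prop}\label{prop-three}
Every psc metric on a closed orientable $3$-manifold is good.
\end{prop}

\begin{proof}
Suppose first that $\Sigma$ is connected. By Marques' theorem \cite{Ma}, all psc metrics on $\Sigma$ are isotopic. By Perelman's work (see \cite{Ma}), $\Sigma$ is a connected sum of spherical space forms and copies of $S^2\times S^1$. In view of Proposition \ref{prop-nut} and Lemma \ref{lem-good}, it suffices to reduce each summand $\Sigma_1$ to $S^3$ by finitely many of the surgeries of Section \ref{sec-nut}.

If $\Sigma_1$ is a spherical space form with noncyclic fundamental group, it is Seifert fibered over a spherical orbifold $S^2(2,q_1,q_2)$ \cite{Sc}. The surgery with $p=2$ gives a Seifert manifold over $S^2$ with at most two exceptional fibers. This is a lens space, $S^3$ or $S^2\times S^1$.

If $\Sigma_1=S^2\times S^1$, the surgery with $p=1$ on the product fibration gives $S^3$.

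Finally, let $\Sigma_1$ be a lens space, the union of two solid tori whose meridians satisfy $\mu\cdot\mu'=q\ge2$. Choose a longitude $\lambda_0$ of the first solid torus with $0<\lambda_0\cdot\mu'<q$, and put $\lambda=\lambda_0+\mu$. Since $\lambda\cdot\mu'\ne0$, there is a circle action without fixed points whose principal orbits have class $\lambda$, and it is free on the first solid torus. Its orbit space is a sphere with at most one cone point, which carries a rotationally symmetric metric of positive curvature. The surgery with $p=1$ on the core of the first solid torus replaces $\mu$ by $\mu-\lambda=-\lambda_0$. The result has fundamental group of order $\lambda_0\cdot\mu'<q$. Repeating this, we reach $S^3$.

If $\Sigma$ is disconnected, use Lemma \ref{lem-jet} to make the metric round near two points in different components. This changes the volumes by an arbitrarily small amount. Proposition \ref{prop-handle}(iii), with $Y=S^0$ and $X$ an interval, gives a cobordism to a psc manifold with one component fewer. Rescale by a factor slightly greater than $1$, and conclude by Lemma \ref{lem-good} and induction.
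\end{proof}

We also note that \emph{a manifold $M$ with a horizon is orientable}. Otherwise its orientation cover is connected and has two ends. Minimize area among hypersurfaces separating one end from the other end and the boundary. Large spheres and the minimal boundary are barriers, so we obtain a compact minimal hypersurface that is not contained in the boundary. Its projection to $M$ contradicts Definition \ref{def-horizon}. Capping off the end of $M$, we see that a horizon bounds a compact orientable manifold.

\begin{proof}[Proof of Theorem \ref{thm-three}]
If (i) holds, then $\Sigma$ is orientable, and it admits a psc metric by Theorem \ref{thm-known}. This gives (ii). If (ii) holds, then $\Sigma$ is orientable and admits a psc metric, so Propositions \ref{prop-three} and \ref{prop-vacuum} give (iii). Clearly (iii) implies (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-metric}]
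By Lemma \ref{lem-collar} there is a mean convex cobordism from $\gamma$ to a psc metric $\gamma_1$ with $\m_0(\gamma_1)<m$. By Proposition \ref{prop-three}, $\gamma_1$ has a regular end of mass less than $m$. Glue the two, and raise the mass to $m$ far out by increasing $m(r)$ in \eqref{eq-schw}. Lemma \ref{lem-horizon} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-high}]
Necessity has been shown above. For the converse it suffices, by Proposition \ref{prop-vacuum}, to find a good metric on $\Sigma$.

We use the bordism argument of \cite{GL}. Let $\Sigma_0$ be connected. Suppose that either $\Sigma$ is spin and spin bordant to $\Sigma_0$, or $\Sigma$ is not spin and is oriented bordant to $\Sigma_0$. After interior surgeries the bordism $W$ is simply connected and $\pi_2(\Sigma)\to\pi_2(W)$ is onto. So $(W,\Sigma)$ is $2$-connected and $(W,\Sigma_0)$ is $1$-connected. As $\dim W\ge6$, handle cancellation \cite{Wa} shows that $\Sigma$ is obtained from $\Sigma_0$ by surgeries on spheres $S^k$ with $1\le k\le d-3$. By Proposition \ref{prop-surgery}, $\Sigma$ has a good metric if $\Sigma_0$ does.

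If $\Sigma$ is not spin, or is a spin boundary, take $\Sigma_0=S^d$. Otherwise $[\Sigma]$ is a nonzero element of the kernel of $\Omega_d^{\mathrm{Spin}}\to\Omega_d^{\mathrm{SO}}$. By Anderson, Brown and Peterson \cite{ABP} (see also \cite[Chapter XI]{Sto}), this forces $d\equiv1$ or $2\pmod8$ and $[\Sigma]=[Z\times S^1]$, where $S^1$ has the nonbounding spin structure.

Recall that $\alpha:\Omega_*^{\mathrm{Spin}}\to KO_*$ is a surjective ring homomorphism that vanishes on psc manifolds. Multiplication by $\alpha(S^1)$ is injective on $KO_{8j+1}$, and is reduction modulo $2$ on $KO_{8j}=\Z$. Since $\alpha(\Sigma)=0$ and $2[S^1]=0$, we may change $[Z]$ by twice a class so that $\alpha(Z)=0$. By Stolz's theorem \cite{St}, $Z$ can then be taken simply connected and psc. It has dimension at least $8$, so Proposition \ref{prop-ring} allows us to take $\Sigma_0=Z\times S^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-spacetime}]
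Take a connected oriented cobordism $W$ from $S^d$ to $\Sigma$, with no handles of index $0$ or $n$. After the $1$-handles, the level set is a connected sum of copies of $S^{d-1}\times S^1$. This is also obtained from $S^d$ by attaching $(n-2)$-handles, and we use those instead. Read from $\Sigma$, the new cobordism $W$ has a Morse function $F$ with all indices at most $n-2$.

Join $\gamma$ to a psc metric $\gamma_1$ by a collar \eqref{eq-collar}, with $f'(0)=0$, $f'>0$ on $(0,\frac34)$, and $f$ constant afterwards. Give $W$ a metric that is a product near the boundary, equal to $\gamma_1$ on $\Sigma$ and round on $S^d$. The Hessian of $F$ has at least two positive eigenvalues at each critical point, so we can choose the metric to make $F$ admissible there. For large $\Lambda$ we then have, on $W$,
\[
R_g+n(n-1)\Lambda^2>0,\qquad H+d\Lambda>0\ \text{ on the level sets of $F$, at regular points.}
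\]

Form $M$ from the following pieces, in order: the first collar; a long product cylinder over $\gamma_1$; the cobordism $W$; a long round cylinder; a round collar \eqref{eq-collar} with $f$ first constant and then strictly increasing; and a round end, attached as in Lemma \ref{lem-glue}. Extend $F$ to $M$ using the coordinate across the slices, without new critical points.

If the cylinders are long enough, there is a function $\lambda\ge0$ with these properties: it equals $\Lambda$ on $W$; it vanishes near $\Sigma$ and near infinity; it is positive on all the minimal slices other than $\Sigma$; and $2d|\nabla\lambda|\le R_g$ outside $W$. Put $k=\lambda g$. The energy and momentum densities satisfy $2\mu=R_g+n(n-1)\lambda^2$ and $|J|=d|\nabla\lambda|$, so the dominant energy condition holds. The boundary has $\theta^+=0$. Every other level set of $F$ has $\theta^+=H+d\lambda>0$ at its regular points.

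Let $S\ne\Sigma$ enclose $\Sigma$, and consider a maximum point of $F$ on the region between them. It does not lie on $\Sigma$. It is not a critical point, since the Hessian would then be nonpositive on a half-space of directions. So it lies on $S$, which touches the level set from inside, and $\theta^+(S)>0$ there.
\end{proof}

We close with the cases that our method leaves open. Proposition \ref{prop-surgery} shows that connected sums of copies of $S^2\times S^2$, and of copies of $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$, are horizons. So every closed smooth simply connected $4$-manifold of signature zero is homeomorphic to a horizon, but we do not decide which smooth structures occur. Nor do we classify time-symmetric horizons of dimension at least four with arbitrary fundamental group. Finally, all our examples are initial data sets, and we make no claim about stationary black holes.

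\appendix
\section{Invariant metrics}\label{app}

Here we prove Lemma \ref{lem-invariant}. That circle actions with a fixed set of codimension two are flexible for psc metrics was observed by Wiemeler \cite{Wi}.

\begin{proof}[Proof of Lemma \ref{lem-invariant}]
An $O(2)$-invariant metric has the form $\bar g+L^2d\theta^2$, with $\bar g$ a metric on $\Omega$ and $L$ vanishing on $\p\Omega$. Its scalar curvature is $\mathcal PL/L$, where $\mathcal P=-2\Delta_{\bar g}+R_{\bar g}$. The fixed set $\p\Omega$ is totally geodesic with flat normal bundle. By Lemma \ref{lem-jet} we may assume that, near it, the metric is its product with a small round cap. So $\bar g$ is a product near $\p\Omega$, with normal coordinate $\rho$. Since $L>0$ and $\mathcal PL>0$ in the interior, the first Dirichlet eigenvalue $\lambda_1(\bar g)$ of $\mathcal P$ is positive.

Let $\bar g_0$ and $\bar g_1$ arise in this way. There is an isotopy of embeddings $\iota_\tau:\Omega\to\Omega$, starting at the identity, that moves $\Omega$ into an arbitrarily small neighborhood of a spine. Consider the path formed by $\iota_\tau^*\bar g_0$, then $\iota_1^*((1-s)\bar g_0+s\bar g_1)$, and then $\iota_\tau^*\bar g_1$ in reverse. On the first and last parts $\lambda_1>0$ by domain monotonicity. On the middle part $\lambda_1>0$ by the Sobolev inequality, because $\iota_1(\Omega)$ has small volume.

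Make the metrics of this path products near the boundary by a cutoff in $\rho\le\sigma$. This changes them by $O(\sigma)$, changes their scalar curvature by $O(1/\sigma)$, and does not affect the endpoints. For $u$ vanishing on $\p\Omega$ we have $\int_{\rho\le\sigma}u^2\le C\sigma^2\int|\nabla u|^2$. So $\lambda_1$ stays positive for small $\sigma$. After applying diffeomorphisms, we have a path $\bar g_s$ with a common collar coordinate $\rho$.

Solve $\mathcal P\psi_s=1$ with $\psi_s=1$ on $\p\Omega$. Then $\psi_s>0$ by the maximum principle. For large $\Lambda$, the function $\Lambda^{-1}\sin\Lambda\rho$ is a strict supersolution on $0<\rho\le\pi/(2\Lambda)$. For small $\epsilon$, let $L_s$ be the regularized minimum of this function and $\epsilon\psi_s$, extended by $\epsilon\psi_s$. We use a regularization that is concave, nondecreasing and homogeneous of degree one, so that $L_s$ is again a strict supersolution. Then $\bar g_s+L_s^2d\theta^2$ is a path of smooth psc metrics. For fixed $\bar g$, the functions $L$ that give smooth psc metrics form a convex set. So the endpoints of this path are isotopic to the two given metrics.
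\end{proof}

\end{document}
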